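# The Glimm–Lax theorem without smallness for isothermal and nearly isothermal gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** Glimm and Lax proved that bounded data of small oscillation for a genuinely nonlinear 2×2 system give rise to a solution whose variation on an interval of length $t$, at time $t$, is uniformly bounded. We remove the smallness assumption for isothermal gas dynamics. The result persists for adiabatic exponents $\gamma$ in an interval that depends only on the pointwise bounds of the data. This removes the total variation from the Nishida–Smoller condition. For the isothermal gas we also construct solutions in which initial vacuum disappears instantly.

## 1. Introduction

In Lagrangian coordinates, the equations of isentropic gas dynamics for $U=(v,u)$ are
$$v_t-u_x=0,\qquad u_t+p(v)_x=0,\qquad p(v)=v^{-\gamma}/\gamma,\quad \gamma\ge1. \tag{1.1}$$
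An *entropy solution* is a weak solution satisfying the mechanical energy inequality, with the initial data included in both integral formulations.

### Previous results

* **Small oscillation.** Glimm and Lax [14] (see also [4]) constructed solutions with $\mathrm{TV}(U(t);(a,b))\le C(1+(b-a)/t)$ for data that are $L^\infty$-close to a constant. The recent developments of this theory [6, 9, 12] keep that assumption.
* **Large data of bounded variation.** Nishida [20] proved global existence for $\gamma=1$. Nishida and Smoller [21] treated $\gamma>1$ when $(\gamma-1)\mathrm{TV}\,U_0$ is small. Asakura [3] studied the decay of these solutions, and Frid [11] treated periodic data. These works require the initial variation to be at least locally finite. BV bounds for general large data are a well-known open problem [5, §4].
* **Large bounded data.** Compensated compactness gives entropy solutions; see [10, 19] for $\gamma>1$ and [16, 18] for $\gamma=1$. It gives neither a BV bound nor a positive lower bound on the density. The known regularity of such solutions is much weaker than BV [15, 22]. A density bound of order $1/(1+t)$ is known for Lipschitz solutions [7].

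### New results

**Theorem 1.** *For every $M\ge1$ there are $\gamma_M>1$ and $C_M$ with the following property. Let $1\le\gamma\le\gamma_M$, and let $U_0$ be measurable with*
$$M^{-1}\le v_0\le M,\qquad |u_0|\le M .$$
*Then (1.1) has a global entropy solution $U\in C((0,\infty);L^1_{\rm loc})$ with data $U_0$ such that, for all $t>0$:*

(a) *$C_M^{-1}\le v\le C_M$ and $|u|\le C_M$;*

(b) *$\mathrm{TV}(U(t);(a,b))\le C_M\big(1+\frac{b-a}{t}\big)$ for all $a<b$;*

(c) *$\mathrm{TV}(U(t);\mathbb R)\le C_M(1+\mathrm{TV}\,U_0)$ if $U_0$ has bounded variation;*

(d) *if $U_0$ has period $\Lambda$, then so does $U(t)$, and its variation per period is at most $C_M\Lambda/t$.*

For $\gamma=1$ there is thus no restriction on the size of the data. For $1<\gamma\le\gamma_M$, the product $(\gamma-1)\mathrm{TV}\,U_0$ may be arbitrarily large or infinite.

The second theorem concerns the isothermal equations in Eulerian coordinates,
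$$\rho_t+(\rho u)_y=0,\qquad (\rho u)_t+(\rho u^2+\rho)_y=0 . \tag{1.2}$$
Its pointwise hypothesis is that of the compensated compactness theory [16, 8], and it allows vacuum.

**Theorem 2.** *Let $\rho_0\ge0$ and $u_0$ be measurable, with*
$$\rho_0e^{|u_0|}\le M,\qquad \int_{-\infty}^0\rho_0\,dy=\int_0^\infty\rho_0\,dy=\infty .$$
*Then (1.2) has a global entropy solution with these data such that $\rho e^{|u|}\le M$ and*
$$\log\rho,\ u\ \in L^\infty_{\rm loc}\big((0,\infty);BV_{\rm loc}(\mathbb R)\big).$$
*In particular, $\rho$ is bounded away from zero on every compact subset of $\{t>0\}$.*

Like the Glimm–Lax theorem, these are existence statements, and we do not claim uniqueness. Nor do we treat a fixed $\gamma>1$ with data of arbitrary amplitude. Theorem 1 is false in that generality, since the Riemann data $v_0=1$, $u_0=M\operatorname{sgn}x$ produce vacuum when $(\gamma-1)M\ge2$.

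### Method

The starting point is the damping estimate of Amadori and Corli [1, Lemma 5.6 and Appendix B]. When a rarefaction meets a shock of its own family, the reflected wave is weaker by an explicit factor that depends on the size of the shock. They use this to control phase interfaces and non-physical fronts. We use it to bound the total creation and destruction of waves by the decrease of Nishida's functional.

We combine it with two new estimates, both uniform up to vacuum.

1. A wave that survives for unit time travels a definite distance, however often it is reflected (Lemma 5).
2. The total distance travelled by shocks, weighted by strength, is controlled by the creation and destruction of waves (Lemma 6).

Together these show that a local variation $N$ drops to $O(N^{7/8})$ in unit time. Both theorems follow by iteration. The weight in Lemma 6 is Lax's integrating factor [17]. Following waves through their reflections is in the spirit of [23, 3].

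## 2. Waves and front tracking

Let $\theta=(\gamma-1)/2\in[0,1]$ and set
$$c(v)=v^{-1-\theta},\qquad \ell(v)=\int_1^v c(s)\,ds,\qquad \Sigma=\{(v,u):|u|\le\ell(v)\}.$$
The set $\Sigma$ is convex, and on it
$$v\ge1,\qquad |u|\le\ell\le\log v,\qquad p\le c\le 1/v . \tag{2.1}$$

### Wave curves

Write $[f]=f_{\rm right}-f_{\rm left}$. The signed strength of a 1-wave (moving left) is $\alpha=[\ell]$, and that of a 2-wave (moving right) is $\alpha=-[\ell]$. Rarefactions have $\alpha>0$ and shocks have $\alpha<0$. Let $c_-<c_+$ be the sound speeds on the two sides of the wave.

For both families $[u]=H$, where $H=\alpha$ for a rarefaction. Since $dp=-c\,d\ell$ and $dv=d\ell/c$, a shock satisfies
$$H=\alpha\sqrt{\langle c\rangle\langle 1/c\rangle}\le\alpha,\qquad \sigma_{RH}=\sqrt{\langle c\rangle/\langle 1/c\rangle}.$$
Here $\sigma_{RH}$ is its absolute speed and $\langle\cdot\rangle$ is the mean over its $\ell$-interval. With the state on one side fixed, $dH/d\alpha\ge1$, by the arithmetic–geometric mean inequality.

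For $\theta=0$ we have $c=e^{-\ell}$ and $\sigma_{RH}=\sqrt{c_-c_+}$. Moreover $H=H_0(\alpha)$, where for $a\ge0$
$$H_0(a)=a,\qquad H_0(-a)=-g(a),\qquad g(a)=2\sinh(a/2).$$
On bounded $\ell$-ranges, $c=(1-\theta\ell)^{(1+\theta)/\theta}$ is smooth in $(\theta,\ell)$ near $\theta=0$. Hence, with $\bar\ell$ the midpoint of the $\ell$-interval and $G$ a smooth function,
$$H=H_0(\alpha)+\theta\min(\alpha,0)^3\,G(\alpha,\bar\ell,\theta),\qquad \sigma_{RH}=\sqrt{c_-c_+}\,\big(1+O(\theta|\alpha|)\big). \tag{2.2}$$

Consider Riemann data in $\Sigma\cap\{\ell\le K\}$, with $2K\theta<1$. The sum of the two velocity jumps increases with the middle value $\ell_m$, with slope at least 2. It is at most $u_r-u_l$ at $\ell_m=0$ and at least $u_r-u_l$ at $\ell_m=2K$. So the Riemann problem is uniquely solvable, with $\ell_m\le2K$. Since $H\le\alpha$,
$$u_m-\ell_m\le u_l-\ell_l\le0,\qquad u_m+\ell_m\ge u_r+\ell_r\ge0 .$$
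Thus the solution stays in $\Sigma$.

### The scheme

Fix $\delta>0$. Take step data in $\Sigma$ with finitely many jumps. For periodic data we work on the circle.

At each initial jump and each collision, solve the Riemann problem exactly. Split a rarefaction of strength greater than $\delta$ into fronts of strength at most $\delta/2$. Every other nonzero wave becomes a single front. Give each front an absolute speed $\sigma$ with
$$c_-<\sigma<c_+,\qquad |\sigma-\sigma_0|\le\delta|\alpha|,\qquad \sigma_0=\begin{cases}\sigma_{RH}&\text{for a shock,}\\ c_+&\text{for a rarefaction.}\end{cases} \tag{2.3}$$
By avoiding countably many values of each speed, we arrange that only two fronts meet in a collision and that no collision occurs at a rational time. Simultaneous collisions at different points are treated one at a time.

By (2.3), $\sigma<1$, and two rarefactions of the same family never collide. Where $\ell\le K$, a front with signed speed $\dot x$ satisfies
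$$|\dot x[v]+[u]|+|\dot x[u]-[p]|\le C(K)\,\delta|\alpha| . \tag{2.4}$$
Its energy production is also at most $C(K)\delta|\alpha|$.

Define
$$V(t;I)=\sum_{\text{fronts in }I\text{ at time }t+}\big(2|\alpha|-[u]\big).$$
This is a form of Nishida's functional. A rarefaction contributes $\alpha$ and a shock contributes $2|\alpha|+|[u]|$. So $V$ bounds both $\mathrm{TV}\,\ell$ and $\mathrm{TV}\,u$.

In a Riemann fan, $|\alpha_1|+|\alpha_2|$ equals $|[\ell]|$ if the two signs differ, and is at most $|[u]|$ otherwise. Therefore
$$V(\text{fan})\le3\big(|[\ell]|+|[u]|\big). \tag{2.5}$$

### Damping at a collision

Let $S_i$ and $R_i$ be the total absolute strengths of the $i$-shocks and $i$-rarefactions. Put $R=R_1+R_2$ and $L=R+S_1+S_2$. Write $\Delta$ for the change at a collision, and define its *turnover* by
$$\omega=\sum_{i=1,2}\big(|\Delta S_i|+|\Delta R_i|\big).$$
The total jump of $u$ is unchanged, so $\Delta V=2\Delta L$.

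**Lemma 1.** *Let fronts of strengths $\alpha,\beta$ collide, with incoming states in $\Sigma\cap\{\ell\le K\}$. Let $V_{\rm in}$ be their contribution to $V$, and let $\theta$ be small in terms of $K$. There is a number $D\ge0$, determined by the incoming families and strengths, such that*
$$|\Delta V+D|\le C(K)\theta|\alpha\beta|,\qquad \omega\le2\Delta R+(1+V_{\rm in})D+C(K)\theta|\alpha\beta| .$$

*Proof.* First let $\theta=0$, and put $D=-2\Delta L$. Fronts of different families cross with unchanged strengths. Fronts of the same family produce a reflected wave $\tau$ and a transmitted wave $\alpha+\beta+\tau$, where
$$H_0(\tau)+H_0(\alpha+\beta+\tau)=H_0(\alpha)+H_0(\beta). \tag{2.6}$$
The left side is increasing in $\tau$.

For two shocks, testing (2.6) at $\tau=0$ and at $\tau=|\alpha+\beta|$ shows that $\tau$ lies between these values. Hence $D=0$ and $\omega=2\tau=2\Delta R$.

For a shock $-a$ and a rarefaction $b$, testing at $\tau=0$ and $\tau=-b$ gives $\tau=-r$ with $0<r<b$. There are two cases.

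* If $b-a-r\le0$, then $\Delta R=-b$, $\omega=2b$ and $D=4(b-r)$. By (2.6),
$$b+g(r)=g(a)-g\big(a-(b-r)\big)\le(b-r)\cosh(a/2).$$
This is the Amadori–Corli estimate.
* If $b-a-r>0$, then $\Delta R=-(a+r)$, $\omega=2(a+r)$ and $D=4a$. By (2.6),
$$a+r+g(r)=g(a)\le a\cosh(a/2).$$

In both cases
$$\omega=2\Delta R+4|\Delta R|\le2\Delta R+\cosh(a/2)\,D .$$
Also $\cosh(a/2)\le1+g(a)/2\le1+V_{\rm in}$. By (2.2), this last inequality remains true for small $\theta>0$.

Now let $\theta>0$, and keep the isothermal value of $D$. The isothermal outgoing strengths are $C^2$ functions of $(\alpha,\beta)$, because $H_0\in C^2$ and $H_0'\ge1$. They give the correct total jump of $\ell$. By (2.2), they give the correct total jump of $u$ up to an error $\theta F(\alpha,\beta)$. Here $F$ is bounded in $C^2$ in terms of $K$ and vanishes when $\alpha\beta=0$, so $|F|\le C(K)|\alpha\beta|$.

The equation for $\ell_m$ has slope at least 2. Hence the true outgoing strengths differ from the isothermal ones by at most $C(K)\theta|\alpha\beta|$. Finally, $\Delta L$, $\Delta R$ and $\omega$ are Lipschitz functions of these strengths. ∎

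## 3. Estimates in a trapezoid

A *trapezoid* with base $(a,b)$ at time $s$ and height $h$ is a set
$$\mathcal T=\{(t,x):s<t<s+h,\ x\in I(t)\},\qquad I(t)=(a+t-s,\ b-t+s).$$
Fronts can leave through its sides but cannot enter through them. Let $D(\mathcal T)$ and $\omega(\mathcal T)$ be the sums of $D$ and $\omega$ over the collisions in $\mathcal T$.

Since $|u|\le v$, the sides contribute nonpositively to the balance of $v$. So by (2.4), as long as $\ell\le K$,
$$\frac d{dt}\int_{I(t)}v\,dx\le C(K)\,\delta\,V(t;I(t)). \tag{3.1}$$

Below, $C$ denotes absolute constants and $C_*$ denotes constants depending only on parameters $K,N$. The symbol $o(1)$ denotes a quantity that tends to zero as $(\theta,\delta)\to0$, uniformly for fixed $K,N$.

**Lemma 2.** *Suppose that $n:=V(s;I(s))\le N$ and that $\ell\le K$ on the base at time $s+$. Let $\theta,\delta$ be small in terms of $K,N$. Then in $\mathcal T$, as long as the scheme is defined,*
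$$\ell\le K+N+1,\qquad V(t;I(t))\le n+o(1),\qquad D(\mathcal T)\le n+o(1),$$
$$\sum_{\rm collisions}|\alpha\beta|\le C_*,\qquad \omega(\mathcal T)\le3n\big(1+D(\mathcal T)\big)+o(1).$$
*The thresholds and errors do not depend on the dimensions of $\mathcal T$.*

*Proof.* Write $V=V(t;I(t))$, and let $V_{\rm out}$ be the total contribution of the fronts that have left. We show by induction over the collisions that $V+V_{\rm out}\le N+1$. This bound implies $\ell\le K+N+1$, since along the left side $\ell$ changes only when a front leaves.

Assume the bound up to a given collision. Sum Lemma 1 up to and including that collision, and put $E=\sum|\alpha\beta|$. This gives
$$V+V_{\rm out}+\sum D\le n+C_*\theta E. \tag{3.2}$$
Since $\sum\Delta R\le V+V_{\rm out}$, it also gives
$$\sum\omega\le2n+(1+V_{\max})\sum D+C_*\theta E, \tag{3.3}$$
where $V_{\max}\le N+1$ is the largest earlier value of $V$.

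Let $Q$ be Glimm's potential [13], the sum of the products of absolute strengths over approaching pairs in $I(t)$. A pair is approaching if it consists of a 2-front to the left of a 1-front, or of two fronts of one family that are not both rarefactions. Exits do not increase $Q$, and at a collision $\Delta Q\le-|\alpha\beta|+(N+1)\omega$. Thus
$$E\le N^2+(N+1)\sum\omega\le C_*(1+\theta E).$$
For small $\theta$ this gives $E\le C_*$. Then (3.2) closes the induction and gives $V_{\max}\le n+o(1)$. The last assertion follows from (3.3). ∎

The next lemma is essentially [2, Lemma 2.5].

**Lemma 3.** *Suppose the scheme is defined on $[0,T)$, its states stay in a compact set, and $\sum\omega<\infty$. Then there are finitely many collisions in $[0,T)$.*

*Proof.* A collision has at most one incoming rarefaction of each family. Hence $\sum_{\rm rarefactions}(\alpha-\delta/2)_+$ increases by at most $\omega$ at a collision, and by at most $\omega-\delta/2$ if a rarefaction is split. So there are finitely many splittings.

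After the last splitting the number of fronts is nonincreasing, and so eventually constant. From then on, every collision emits one front of each family. Label the positions $x_j(t)$ in increasing order. They are Lipschitz functions.

If there are infinitely many collisions, take a maximal block of indices $j<\dots<k$ in which every consecutive pair collides infinitely often. Then $x_j(T-)=x_k(T-)$. In the periodic case this equality also shows that the block is finite. By maximality, $x_j$ eventually always moves left and $x_k$ always moves right. This is a contradiction. ∎

Consequently, the scheme can be continued across any strip covered by trapezoids to which Lemma 2 applies.

## 4. The one-step estimate

**Proposition 4.** *There is an absolute constant $C_0\ge1$ with the following property. Let $A,N\ge1$, and let $\theta,\delta$ be small in terms of $A,N$. If the scheme is defined up to time 1 and*
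$$\int_{-4}^4v(0,x)\,dx\le A,\qquad V(0;(-4,4))\le N,$$
*then*
$$V(1;(-1,1))\le e^{C_0A^2}N^{7/8}.$$

Throughout this section we work in the trapezoid $\mathcal T_0$ with base $(-4,4)$ and height 1. Lemma 2 applies to it with $K=\log A+N$. In particular $v\le C_*$.

Put $w=c^{-1/2}$. By Lemma 2 and (3.1), for small $\theta,\delta$ we have in $\mathcal T_0$
$$V(t;I(t))\le N+1,\qquad \int_{I(t)}v\,dx\le2A,\qquad pv\ge\tfrac12,\qquad w\le2\sqrt v. \tag{4.1}$$
We also have
$$\sigma\le2v^{-1/2}\quad\text{on both sides of every front.} \tag{4.2}$$
Indeed, $\sigma_{RH}^2$ is the mean of $c^2\le v^{-2}$ over the $v$-interval of the shock, so it is at most $1/(v_lv_r)$. For a rarefaction, $\sigma\le c_-+o(1)$.

### 4.1 Surviving waves must travel

**Lemma 5.** *Let $x:[0,1]\to(-2,2)$ be a continuous path that runs along fronts of either family. Then*
$$\mathcal L:=\int_0^1|\dot x|\,dt\ge e^{-CA^2}.$$

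*Proof.* On $[0,1]\times(-3,3)$ define
$$X=\int_0^xv(t,z)\,dz+\int_0^tu(s,0)\,ds,\qquad \psi=\int_0^xu(t,z)\,dz-\int_0^tp(v(s,0))\,ds .$$
These functions are continuous and piecewise affine. By (2.4),
$$X_x=v,\qquad X_t=u+o(1),\qquad \psi_x=u,\qquad \psi_t=-p+o(1).$$
At each time, the oscillation of $X$ in $x$ is at most $2A$. Since $|u|\le v$, the mean of $X$ over $0<x<1$ has time derivative bounded by $2A+o(1)$. Hence $|X|\le CA$.

*Step 1: every particle feels a definite average pressure.* Let $\chi(t)=t(1-t)$ and
$$P(x)=\int_0^1\chi p\,dt,\qquad \tilde P(x)=\int_0^1\chi'\psi\,dt=P(x)+o(1).$$
Then
$$\tilde P'(x)=\int_0^1\chi'u\,dt=2\int_0^1X\,dt-X(0,x)-X(1,x)+o(1).$$
So $|\tilde P'|\le C_1A$ for an absolute constant $C_1\ge1$.

Put $x_0=x(0)$. For $0\le z\le1$ we get $P(x_0+z)\le\eta+C_1Az$, where $0<\eta=P(x_0)+o(1)$. On the other hand, Cauchy–Schwarz and $pv\ge\frac12$ give $1/P\le C\int_0^1v\,dt$. Therefore
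$$\frac1{C_1A}\log\Big(1+\frac{C_1A}{\eta}\Big)\le\int_0^1\frac{dz}{P(x_0+z)}\le CA .$$
It follows that $\eta\ge e^{-CA^2}$, and hence
$$\psi(0,x_0)-\psi(1,x_0)\ge e^{-CA^2}-o(1). \tag{4.3}$$

*Step 2: a short path feels little pressure.* Along the path,
$$\frac d{dt}\psi(t,x(t))=\dot x\,u-p+o(1),$$
where we may take the traces from the side with larger $v$. On that side $p\le c_-\le\sigma$. By (2.1) and (4.2),
$$\sigma|u|\le\sqrt{2\sigma}\,v^{-1/4}\log v\le C\sqrt\sigma .$$
Thus $|\psi(1,x(1))-\psi(0,x_0)|\le C\sqrt{\mathcal L}+o(1)$.

Also $|u|\le\sqrt v$ and $|x(1)-x_0|\le\mathcal L$, so $|\psi(1,x(1))-\psi(1,x_0)|\le\sqrt{2A\mathcal L}$. Comparing with (4.3) gives $C\sqrt{A\mathcal L}\ge e^{-CA^2}-o(1)$, which proves the lemma. ∎

Define the strength-weighted distance travelled by
$$\mathcal I=\int_0^1\sum_{\text{fronts in }(-2,2)}|\alpha|\,\sigma\,dt .$$
We claim that
$$\mathrm{TV}(\ell(1);(-1,1))\le e^{CA^2}\big(\mathcal I+o(1)\big). \tag{4.4}$$

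To see this, work in the trapezoid with base $(-2,2)$ and height 1. For a point on a front, let $d\le1$ be the least value of $\int|\dot x|\,dt$ over the front paths joining time 0 to that point. Let $\Phi(t)=\sum|\alpha|\,d$, summed over the fronts in the section at time $t$.

We have $\Phi(0+)=0$, and $\Phi'=\sum|\alpha|\sigma$ between collisions and exits. Exits decrease $\Phi$. At a collision, the outgoing fronts inherit the smaller of the two incoming values of $d$. So by Lemma 1,
$$\Delta\Phi\le(\Delta L)_+\le C_*\theta|\alpha\beta| .$$
By Lemma 2, $\Phi(1)\le\mathcal I+o(1)$. By Lemma 5, $d\ge e^{-CA^2}$ at time 1. This proves (4.4).

### 4.2 The distance travelled by shocks

For a front, put $\kappa=\sqrt{c_+}-\sqrt{c_-}$. The derivative $|d\sqrt c/d\ell|=\frac{1+\theta}2v^{(\theta-1)/2}$ lies between $c/2$ and 1. Hence
$$\tfrac12|[p]|\le\kappa\le|\alpha| . \tag{4.5}$$
For a space-time region $\mathcal T$, let
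$$J(\mathcal T)=\int\sum_{\text{shocks in }\mathcal T\text{ at time }t}\kappa\;dt .$$

**Lemma 6.** *Let $\mathcal T\subset\mathcal T_0$ be a trapezoid with rational base time $s$ and rational height $\lambda$. Then*
$$J(\mathcal T)\le2\int_{I(s)}w\,dx+C\lambda\,\omega(\mathcal T)+\lambda\,o(1).$$

*Proof.* We estimate the 2-shocks. The 1-shocks are treated by the symmetry $(x,u)\mapsto(-x,-u)$.

*Step 1: markers.* Call a 2-front in $\mathcal T$ *lasting* if some forward chain of 2-fronts of the same type (all shocks or all rarefactions) joins it to the top or to a side of $\mathcal T$. Call a 2-shock *old* if some backward chain of 2-shocks joins it to the base. The *markers* are the lasting 2-rarefactions and the 2-shocks that are both old and lasting.

At each time, the 2-fronts that are not markers have total strength at most $3\omega(\mathcal T)$, for the following reasons.

* The total strength of the 2-shocks that are not old is zero at the base. It can increase only at a collision whose outgoing 2-shock is not old. Then no incoming 2-shock is old, so the increase is $\Delta S_2\le\omega$.
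* The total strength of the non-lasting 2-shocks is zero at the top, and none of them exits. It can decrease only at a collision with a non-lasting incoming 2-shock. Then no outgoing 2-shock is lasting, so the decrease is at most $|\Delta S_2|\le\omega$.
* The preceding argument applies equally to the non-lasting 2-rarefactions.

*Step 2: a width functional.* Let $\Omega(t)$ be the set of $x\in I(t)$ for which the nearest marker to the right exists and is a shock. Put
$$Z(t)=\int_{\Omega(t)}w\,dx .$$

The function $Z$ has no upward jumps. Indeed, a collision with an incoming marker has an outgoing marker of the same type. An outgoing marker shock requires an incoming marker shock. The outgoing 2-fronts of a collision all have one type. So a collision can change $\Omega$ only by creating a marker rarefaction, and this shrinks $\Omega$. Exits do not enlarge $\Omega$ either.

*Step 3: its derivative.* The set $\Omega(t)$ is a union of intervals $(y(t),z(t))$ that contain no markers. The right end $z$ is a marker shock. The left end $y$ is a marker or the left side of $\mathcal T$. Every marker shock is the right end of exactly one such interval.

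On each side of a curve with speed $\dot x$, put $\mu=(\dot x-c)w$. Differentiating, and telescoping the jumps of $cw$, we obtain
$$\frac d{dt}\int_y^zw\,dx=\mu(z-)-\mu(y+)-\sum_{\text{fronts in }(y,z)}[\mu].$$
We evaluate the terms using (2.2) and (2.3).

* At a 1-front, $[\mu]=[\sqrt c\,]\big(\sigma/\sqrt{c_-c_+}-1\big)=|\alpha|\,o(1)$.
* At a 2-shock, the left trace of $\mu$ is $(\sigma-c_+)/\sqrt{c_+}=-\kappa+|\alpha|\,o(1)$. It is negative, and the right trace is positive.
* At a 2-rarefaction, the right trace is $(\sigma-c_+)/\sqrt{c_+}=|\alpha|\,o(1)$. Both traces are bounded in absolute value by $(c_+-c_-)/\sqrt{c_-}\le3|\alpha|$.
* On the left side of $\mathcal T$, $\mu=(1-c)w\ge0$.

Apart from the errors $|\alpha|\,o(1)$, the only positive terms therefore come from 2-rarefactions that are not markers. By Step 1,
$$Z'\le-\sum_{\text{marker shocks}}\kappa+C\omega(\mathcal T)+o(1).$$
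By Step 1 and (4.5), the other 2-shocks have $\sum\kappa\le3\omega(\mathcal T)$. Now integrate in time, using $Z\ge0$ and $Z(s+)\le\int_{I(s)}w\,dx$. ∎

### 4.3 Proof of Proposition 4

Let $\mathcal R=(0,1)\times(-2,2)$. When a front of either family passes a point, $\ell$ at that point changes by $\alpha$. Hence
$$\int_0^1\sum_{\text{fronts in }(-2,2)}\alpha\,\sigma\,dt=\int_{-2}^2\big(\ell(1,x)-\ell(0,x)\big)dx\le2A .$$
For a shock, $\sigma_{RH}|\alpha|\le\sigma_{RH}|[u]|=|[p]|\le2\kappa$. Since $|\alpha|=\alpha+2\max(-\alpha,0)$, we get
$$\mathcal I\le2A+4J(\mathcal R)+o(1). \tag{4.6}$$

Let $h=1/\lceil\sqrt N\rceil$. For integers $0\le i<1/h$ and $-2/h\le j<2/h$, consider the trapezoid of height $h$ with base $((j-1)h,(j+2)h)$ at time $ih$. We call these trapezoids *cells*. There are $4h^{-2}$ of them. They lie in $\mathcal T_0$, cover $\mathcal R$ apart from finitely many times, and overlap at most three times.

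Let $n_{\mathcal T}$ be the value of $V$ on the base of a cell $\mathcal T$. Lemma 2 for $\mathcal T_0$ gives
$$\sum_{\rm cells}n_{\mathcal T}\le\frac{3(N+1)}h\le CN^{3/2},\qquad \sum_{\rm cells}\big(1+D(\mathcal T)\big)\le4h^{-2}+3(N+1)\le CN .$$
Now apply Lemma 2 in each cell, with parameters $K+N+1$ and $N+1$. By Cauchy–Schwarz,
$$\sum_{\rm cells}\sqrt{\omega(\mathcal T)}\le CN^{5/4}+o(1). \tag{4.7}$$

By (4.1), the integral of $w$ over any section of a cell is at most $W:=2\sqrt{6hA}$. Cut a cell into $k$ trapezoids of height $h/k$ and apply Lemma 6 to each:
$$J(\mathcal T)\le2kW+\frac{Ch}k\,\omega(\mathcal T)+o(1).$$
The error is uniform in $k$. The choice $k=1+\lfloor\sqrt{h\,\omega(\mathcal T)/W}\rfloor$ gives
$$J(\mathcal T)\le CW+C\sqrt{hW\omega(\mathcal T)}+o(1).$$
Summing over the cells and using (4.7),
$$J(\mathcal R)\le CA^{1/2}h^{-3/2}+CA^{1/4}h^{3/4}N^{5/4}+o(1)\le CA^{1/2}N^{7/8}.$$

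With (4.4) and (4.6), this yields $\mathrm{TV}(\ell(1);(-1,1))\le e^{CA^2}N^{7/8}$. Finally, on $(-1,1)$ at time 1 we have $|u|\le\ell$ and $\min\ell\le\log A$. Therefore
$$V\le2\,\mathrm{TV}\,\ell+2\max\ell\le4\,\mathrm{TV}\,\ell+2\log A .$$
This proves Proposition 4. ∎

## 5. Proof of Theorem 1

*Normalization.* System (1.1) is invariant under
$$(v,u,x)\mapsto(\nu v,\ \nu^{-\theta}u,\ \nu^{-1-\theta}x).$$
Take $\nu=Me^{M+1}$. For small $\theta$ we have $\ell(e^{M+1})\ge M$. The rescaled data then lie in the convex set $\Sigma\cap\{v\le A_0\}$, where $A_0=M^2e^{M+1}$. Set
$$A=10A_0+1,\qquad N=\big(9e^{C_0A^2}\big)^8 .$$
Choose $\gamma_M>1$ so that the above holds, and so that Proposition 4 and Lemma 2 (with $K=\log A+N$) apply for $\gamma\le\gamma_M$ and small $\delta$. All these choices depend only on $M$.

*Step data.* Choose a rational $t_0>0$ smaller than $1/20$ of the least distance between jumps, and put $t_k=2^kt_0$. We claim that for each $k$ and all sufficiently small $\delta$, the scheme exists up to time $t_k$ and
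$$V(t_k;I)\le N,\qquad \int_Iv(t_k,x)\,dx\le At_k\qquad\text{for all open intervals with }|I|=8t_k . \tag{5.1}$$

Up to time $t_0$ there are no collisions, and an interval of length $8t_0$ meets at most one fan. So (5.1) for $k=0$ follows from (2.5) and (3.1).

Assume (5.1) up to index $k$. Lemmas 2 and 3 continue the scheme to time $t_{k+1}$. For $t\le t_{k+1}$ they give
$$v\le C_M,\qquad V(t;(a,b))\le C_M\Big(1+\frac{b-a}{\max(t,t_0)}\Big), \tag{5.2}$$
with $C_M$ independent of $k$.

The scheme and $V$ are invariant under translations and under dilations of $(t,x)$, with rational time shifts and dilation factors. Apply Proposition 4 on $[t_k,2t_k]$. An interval of length $8t_{k+1}$ is covered by nine open intervals of length $2t_k$. So on such an interval
$$V(t_{k+1};I)\le9e^{C_0A^2}N^{7/8}=N .$$
Next, integrate (3.1) from time 0 and use (5.2):
$$\int_Iv(t_{k+1},x)\,dx\le\big(10A_0+C_M(k+2)\delta\big)t_{k+1}.$$
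This is at most $At_{k+1}$ for small $\delta$, which proves the claim. Only the threshold for $\delta$ depends on $k$; the threshold for $\theta$ does not.

*The bound (c).* Let $T_0=\mathrm{TV}\,\ell(v_0)+\mathrm{TV}\,u_0$. Moving from left to right, remove a point each time the variation accumulated since the last removed point exceeds 1. At most $T_0$ points are removed, and the variation on each remaining open interval is at most 1.

By (2.5) and Lemma 2, $V\le4$ on every section of every trapezoid based in one of these intervals. At time $t$, the rest of the line is covered by at most $T_0$ intervals of length $3t$. By (5.2),
$$V(t;\mathbb R)\le C_M(1+T_0). \tag{5.3}$$

*Limits.* Since all speeds are below 1, (5.2) also gives a local Lipschitz bound in time with values in $L^1_{\rm loc}$. By Helly's theorem, a subsequence converges as $\delta\to0$. By (2.4) and the corresponding energy estimate, the limit is an entropy solution. It satisfies (a)–(c).

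Approximate general data by averages over finer and finer grids. Take the approximations periodic if $U_0$ is periodic, and otherwise extend them by constants outside larger and larger intervals. They stay in $\Sigma\cap\{v\le A_0\}$, have no greater variation than $U_0$, and converge to $U_0$ in $L^1_{\rm loc}$.

The constants in (a)–(c) depend only on $M$. So a subsequence of the corresponding solutions converges in $C_{\rm loc}((0,\infty);L^1_{\rm loc})$. The uniform bounds (a) allow us to pass to the limit in the weak formulation and in the energy inequality, including the initial terms. The variation bounds persist by lower semicontinuity.

For (d), apply (b) to $k$ periods, divide by $k$, and let $k\to\infty$. ∎

## 6. Proof of Theorem 2

Now $\theta=0$ and $\ell=\log v$. Lemma 2 and Proposition 4 then hold for all values of the parameters once $\delta$ is small. So for step data in $\Sigma$ with finitely many jumps, the scheme is global, its states stay in a compact set, and $V(t;\mathbb R)$ is bounded by an integer $\bar N$ independent of $t$ and $\delta$. Let $U$ be a limit of the scheme as $\delta\to0$.

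The next estimate involves neither the variation nor the supremum of the data.

**Lemma 7.** *Let $t>0$, $x_0\in\mathbb R$ and $A=t^{-1}\int_{x_0-6t}^{x_0+6t}v_0\,dx$. Then on $(x_0-t,x_0+t)$, at time $t$,*
$$\mathrm{TV}\log v+\mathrm{TV}\,u+\sup\log v\le e^{CA^2}.$$

*Proof.* By continuity in time and lower semicontinuity, we may assume that $t$ is rational. After rescaling, $t=1$ and $x_0=0$. For $k\ge1$ put
$$h_k=\frac1k-\frac1{k+1},\qquad I_k=\Big(-5+\frac4k,\ 5-\frac4k\Big),\qquad N_k=\max\{1,\lceil V(1/k;I_k)\rceil\}\le\bar N .$$
By (3.1), for small $\delta$ the integral of $v$ over $(-5,5)$ is at most $2A$ at all times in $[0,1]$.

Cover $I_k$ by at most $11/h_k$ intervals $(x-h_k,x+h_k)$ with $x\in I_k$. Each enlarged interval $(x-4h_k,x+4h_k)$ lies in $I_{k+1}$. Apply Proposition 4 on $[\frac1{k+1},\frac1k]$, with parameters $2A/h_k$ and $N_{k+1}$. This gives
$$N_k\le12h_k^{-1}\exp\big(4C_0A^2h_k^{-2}\big)N_{k+1}^{7/8},$$
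and hence
$$\log N_k\le CA^2k^4+\tfrac78\log N_{k+1}.$$

Fix $m$. For $k\le m$ only finitely many parameter values can occur, so one threshold for $\delta$ serves for all these steps. Therefore
$$\limsup_{\delta\to0}\log N_1\le CA^2\sum_{k\ge1}k^4(7/8)^{k-1}+(7/8)^m\log\bar N .$$
Letting $m\to\infty$ proves the variation bounds. The bound on the supremum follows, because the mean of $v$ on $(-1,1)$ is at most $A$. ∎

*Proof of Theorem 2.* Dividing $\rho$ by $M$, we may assume $M=1$. Then $(\rho_0,\rho_0u_0)$ takes values in the compact set
$$\Gamma=\{(\rho,q):0\le\rho\le1,\ |q|\le\rho\log(1/\rho)\}.$$
Approximate it in $L^1_{\rm loc}$ by step functions $(\rho_0^n,\rho_0^nu_0^n)$ with finitely many jumps and values in $\Gamma\setminus\{0\}$.

In the mass coordinate $x=\int_0^y\rho_0^n$, these become step data $(v_0^n,u_0^n)$ in $\Sigma$, with $v_0^n=1/\rho_0^n$. Let $U^n$ be the corresponding solutions constructed above.

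For $r>0$, the integral $\int_{-r}^rv_0^n\,dx$ is the length of the Eulerian interval that carries mass $r$ on each side of the origin. Since $\rho_0$ has infinite mass on both half-lines, this length is bounded in $n$. By Lemma 7, the functions $\log v^n$ and $u^n$, and their variations in $x$, are bounded uniformly in $n$ on compact subsets of $\{t>0\}$.

Define $y=X^n(t,x)$ by $X^n_x=v^n$, $X^n_t=u^n$ and $X^n(0,0)=0$. By Wagner's theorem [24], this change of variables takes bounded entropy solutions of (1.1) with $v$ bounded away from zero to entropy solutions of (1.2). It gives solutions with $\rho^n=1/v^n$ and $(\rho^n,\rho^nu^n)\in\Gamma$.

Since $|u^n|\le v^n$, we have $X^n(t,-t)\le0\le X^n(t,t)$. Since also $X^n_x\ge1$, the set $\{|y|\le r\}$ corresponds at time $t$ to a subset of $\{|x|\le r+t\}$. Variation is invariant under increasing changes of variable. So $\log\rho^n$ and $u^n$, and their variations in $y$, are uniformly bounded on compact subsets of $\{t>0\}$.

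By (1.2), the solutions are then locally equi-Lipschitz in $t>0$ with values in $L^1_{\rm loc}$. A subsequence therefore converges almost everywhere, and the limit satisfies the same bounds.

The fluxes in (1.2), the energy $\frac12\rho u^2+\rho\log\rho$ and the energy flux all extend continuously to $\Gamma$. By dominated convergence, the limit is an entropy solution with the prescribed data. ∎
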